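\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{babel}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\les}{\lesssim}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}

\title[Discrete restriction and eigenfunctions on $\T^3$]
{Discrete restriction beyond the Stein--Tomas exponent and eigenfunctions on $\T^{3}$}
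\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Laplace eigenfunctions with eigenvalue $\la^2$ on a flat three-dimensional
torus are shown to satisfy $\norm{u}_{L^5}\les_\ve\la^\ve\norm{u}_{L^2}$.
This enlarges the range $p\le4$, which dates from 1993, in Bourgain's discrete
restriction conjecture for the sphere, and it passes the exponent given by
Fourier decoupling. The bound follows from an optimal $L^5$ estimate for
lattice points on a positively curved surface in terms of the multiplicity of
their differences. That estimate also yields new Strichartz estimates on
$\T^2$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In 1993 Bourgain formulated two discrete restriction problems on
$\T^d:=(\R/2\pi\Z)^d$. The one for the paraboloid \cite{Bou93a} asks for
Strichartz estimates for the Schr\"odinger equation. The one for the sphere
\cite{Bou93b} concerns solutions of $-\Delta u=\la^2u$, $\la\ge1$. For
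$d\ge3$ the conjecture is that
\begin{equation}\label{eq:conj}
\norm{u}_{L^p(\T^d)}\les_\ve\la^\ve\norm{u}_{L^2(\T^d)}
\qquad\text{for }2\le p\le\frac{2d}{d-2}.
\end{equation}
In dimension $d=3$, where the conjectured endpoint is $p=6$, Bourgain obtained
\eqref{eq:conj} for $p\le4$. The reason is arithmetic: a plane contains only
$O(\la^\ve)$ of the lattice points on the sphere of radius $\la$.

The decoupling theorem of Bourgain--Demeter \cite{BD15}, improving on
\cite{Bou13}, later gave \eqref{eq:conj} in every dimension up to the
Stein--Tomas exponent $2(d+1)/(d-1)$. For $d=3$ this is again $p=4$. For
$d\ge4$ the circle method provides essentially sharp bounds for large $p$
\cite{Bou93b,BD13,BD15}, and incidence geometry has been used to estimate
additive energies of lattice points on spheres \cite{BD15b,BM19,Mud22}. To our
knowledge, however, \eqref{eq:conj} has not been proved for any
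$p>2(d+1)/(d-1)$ in any dimension $d\ge3$.

Curvature alone cannot give such a result, because for the lattice paraboloid
the Stein--Tomas exponent is the true threshold. There the behavior at the
threshold is now understood in low dimensions. Herr--Kwak \cite{HK24} showed
that the $L^4$ Strichartz estimate on $\T^2$ loses exactly
$(\log\#S)^{1/4}$ for data with Fourier support $S$. The $L^6$ estimate on
$\T$ was settled in \cite{DFGGL,LY}, and irrational tori are treated in
\cite{WX}. To go further for the sphere, one needs an argument that
distinguishes it from the paraboloid.

We give such an argument in dimension $d=3$.

\begin{thm}\label{thm:eigen}
Let $M$ be a flat three-dimensional torus and $\ve>0$. Every solution of
$-\Delta u=\la^2u$ on $M$ with $\la\ge1$ satisfies
\begin{equation}\label{eq:eigen}
\norm{u}_{L^5(M)}\les_{M,\ve}\la^\ve\norm{u}_{L^2(M)}.
\end{equation}
\end{thm}

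This is a special case of a general estimate. For a finite set
$A\subset\Z^3$, let $R(A)$ be the least $R\ge1$ such that each $h\neq0$ has at
most $R$ representations $h=a-b$ with $a,b\in A$.

\begin{thm}\label{thm:main}
Let $\Sigma$ be a compact subset of a smooth surface in $\R^3$ with positive
Gaussian curvature, and let $N\ge1$. Suppose that an invertible affine map
sends $A\subset\Z^3$ to a $\frac1N$-separated subset of $\Sigma$. Then, for
all $\ve>0$ and $c:A\to\C$,
\begin{equation}\label{eq:main}
\Big\|\sum_{a\in A}c_ae^{ia\cdot x}\Big\|_{L^5(\T^3)}
\les_{\Sigma,\ve}N^\ve R(A)^{1/5}\norm{c}_{\ell^2}.
\end{equation}
\end{thm}

\begin{rem}\label{rem:implies}
Theorem \ref{thm:eigen} is obtained as follows. After a linear change of
variables, $M=\T^3$ and $\widehat u$ is supported in
$A=\{n\in\Z^3:q(n)=\la^2\}$ for a positive definite real quadratic form $q$. A
linear map sends $A$ to a subset of the unit sphere with separation
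$\gtrsim_M1/\la$. If $h\neq0$ and $n,n+h\in A$, then $n$ lies in a fixed plane
section of the ellipsoid $\{q=\la^2\}$. Hence $R(A)\les_{M,\ve}\la^\ve$ by
Lemma \ref{lem:conic} below.
\end{rem}

The proof of Theorem \ref{thm:main} is a one-step version of the high-low
method of Guth--Solomon--Wang \cite{GSW19} and Guth--Maldague--Wang
\cite{GMW24}. From \cite{GMW24} we take the idea of applying a local
multilinear estimate only where a square function exceeds its mean. Here is
the numerology. Suppose that the exponential sum $f$ has $L^2$ norm one and
that its mass is spread evenly over $B$ caps of diameter $\de$. Then $|f|^2$
can be much larger than $B$ only in those balls of radius $1/\de$ on which the
average of $|f|^2$ is at least twice its global mean. In the transversal case,
the trilinear restriction theorem \cite{BCT06} shows that this happens on a
proportion of about $B^{-3/2}$ of such a ball. The proportion of exceptional
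balls is controlled by the variance of the local average. When $B=\de^{-2}$,
the geometry of the caps bounds this variance by $B^{-1/2}$, which leads to
$p=2(\frac32+\frac12)=4$. We use instead that the variance is a weighted count
of pairs of equal short chords of $A$. This gives $R(A)B^{-1}$, and so
$p=2(\frac32+1)=5$. The count needs the exact frequencies of $f$, which the
pruning of wave packets in \cite{GMW24} would destroy. We avoid pruning by
selecting $\de$ through a stopping time on the coefficients. The reduction to
the transversal case is due to Bourgain--Guth \cite{BG11} and
Bourgain--Demeter \cite{BD15}.

For the paraboloid, $R(A)$ is bounded by the largest number of collinear
frequencies. Rich lines are also what governs the count of rectangles in
\cite{HK24}. Write $P_S$ for the Fourier projection to $S\subset\Z^2$, put
$P_{\le N}:=P_{[-N,N]^2\cap\Z^2}$, and abbreviate
$L^p_{t,x}:=L^p([0,2\pi]\times\T^2)$. We obtain the following Strichartz
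estimates.

\begin{thm}\label{thm:stri}
Let $\ve>0$, $N\ge1$ and $u_0\in L^2(\T^2)$.
\begin{enumerate}
\item[(i)] If $S\subset[-N,N]^2\cap\Z^2$ has at most $R$ points on each line,
then
\[
\norm{e^{it\Delta}P_Su_0}_{L^5_{t,x}}\les_\ve N^\ve R^{1/5}\norm{u_0}_{L^2}.
\]
\item[(ii)] For every integer $j\ge2$,
\[
\norm{e^{it(-\Delta)^j}P_{\le N}u_0}_{L^5_{t,x}}
\les_{j,\ve}N^\ve\norm{u_0}_{L^2}.
\]
\item[(iii)] Let $\omega(\xi):=\xi_1^3+\xi_1\xi_2^2+\xi_2^3$ and
$S:=([N,2N]\times[0,N])\cap\Z^2$. Then, for all $2\le p\le\infty$,
\[
\norm{e^{it\omega(-i\nabla)}P_Su_0}_{L^p_{t,x}}
\les_\ve N^\ve\big(1+N^{1-5/p}\big)\norm{u_0}_{L^2}.
\]
\end{enumerate}
\end{thm}

Part (iii) is sharp up to $N^\ve$ for every $p$. Parts (i) and (iii) show that
neither the power $1/5$ nor the exponent $5$ in Theorem \ref{thm:main} can be
improved; see Remark \ref{rem:sharp}. The remaining range $5<p\le6$ of
\eqref{eq:conj} on $\T^3$ therefore requires more information about the sphere
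than its curvature and the bound on $R(A)$. We leave that range open, and we
prove nothing new about \eqref{eq:conj} for $d\ge4$.

\subsection*{Outline of the paper}
Section \ref{sec:pre} fixes notation and collects the analytic and arithmetic
tools. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and
Theorem \ref{thm:stri} is deduced from it in Section \ref{sec:stri}.

\section{Preliminaries}\label{sec:pre}

The notation $U\les V$ means $U\le CV$ with a constant $C$ whose dependence on
parameters is indicated by subscripts. A dyadic number is an integer power of
$2$, and dyadic squares are half-open. The closed ball with center $x$ and
radius $r$ is $B(x,r)$.

If $F$ is a function on $\R^3$ which is periodic with respect to some lattice,
$\E F$ denotes its mean value over a period. For a periodic set $E$ we put
$\PP(E):=\E1_E$. Mean values are invariant under translations and invertible
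linear changes of variables.

We fix a real, even Schwartz function $\psi$ on $\R^3$ such that $\psi\ge1$ on
$B(0,2)$ and $\widehat\psi$ is supported in $B(0,1)$.

\subsection*{Geometric notation}
Fix $\Lambda\ge1$. In Sections \ref{sec:pre} and \ref{sec:proof} all constants
may depend on $\Lambda$. Let $\mc S$ be the class of smooth $\phi:\R^2\to\R$
with
\[
\phi(0)=0,\qquad\nabla\phi(0)=0,\qquad
\Lambda^{-1}\mathrm{Id}\le D^2\phi\le\Lambda\,\mathrm{Id},\qquad
|D^3\phi|\le\Lambda .
\]
Given $\phi\in\mc S$, we write $\ga(\xi):=(\xi,\phi(\xi))$.

For dyadic $K\ge2$, let $\mc C_K$ be the partition of $[0,1)^2$ into $K^2$
squares of side $1/K$. For $\al\in\mc C_K$, let $3\al$ be the concentric square
of side $3/K$, and let $u_\al$ be the value of $\nabla\phi$ at the center of
$\al$. With $\rho:=3\Lambda/K$ we have
\begin{equation}\label{eq:rho}
|\nabla\phi(\xi)-u_\al|\le\rho\qquad\text{for }\xi\in3\al .
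\end{equation}
A triple $(\al_1,\al_2,\al_3)$ in $\mc C_K$ is \emph{transversal} if the
determinant of the three normal vectors $(-\nabla\phi(\xi_j),1)$ has modulus
at least $K^{-2}$ whenever $\xi_j\in3\al_j$. A family $\mc F\subset\mc C_K$ is
\emph{narrow} if all $u_\al$, $\al\in\mc F$, lie within distance $20\rho$ of
one line.

\begin{lem}\label{lem:dichotomy}
A family $\mc F\subset\mc C_K$ which is not narrow contains a transversal
triple.
\end{lem}

\begin{proof}
Choose $\al_1,\al_2\in\mc F$ maximizing $\ell:=|u_{\al_2}-u_{\al_1}|$. Some
$u_{\al_3}$ has distance more than $20\rho$ from the line through $u_{\al_1}$
and $u_{\al_2}$. In particular $\ell\ge20\rho$, and
\[
\big|(u_{\al_2}-u_{\al_1})\wedge(u_{\al_3}-u_{\al_1})\big|\ge20\rho\ell .
\]
Both factors have length at most $\ell$. By \eqref{eq:rho}, replacing
$u_{\al_j}$ by $\nabla\phi(\xi_j)$ with $\xi_j\in3\al_j$ changes the wedge
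product by at most $4\rho\ell+4\rho^2\le5\rho\ell$. The determinant of the
normals therefore has modulus at least $15\rho\ell\ge K^{-2}$.
\end{proof}

\subsection*{Trilinear restriction and decoupling}
We use the theorem of Bennett--Carbery--Tao in its form for neighborhoods of
surfaces.

\begin{prop}[{\cite[Theorem 1.16 and Lemma 2.2]{BCT06}}]\label{prop:BCT}
Let $\phi\in\mc S$, let $(\al_1,\al_2,\al_3)$ be a transversal triple in
$\mc C_K$, and let $0<\de\le K^{-2}$. Suppose that $F_j\in L^2(\R^3)$ has
Fourier support in the $\de$-neighborhood of $\ga(\al_j)$ for $j=1,2,3$. Then,
for all $x\in\R^3$ and $\ve>0$,
\[
\int_{B(x,1/\de)}|F_1F_2F_3|
\les_{K,\ve}\de^{3/2-\ve}\prod_{j=1}^3\norm{F_j}_{L^2(\R^3)} .
\]
\end{prop}

Decoupling is needed only for plane curves.

\begin{prop}[{\cite[Theorem 1.1 and Section 7]{BD15}}]\label{prop:BD}
Let $C\ge1$, and let $\sigma$ be smooth on $[-C,C]$ with
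$C^{-1}\le\sigma''\le C$ and $|\sigma'''|\le C$. Let $J_i\subset[-C,C]$ be
intervals of length at most $C/K$ such that no point lies in more than $C$ of
them. Suppose that the Schwartz functions $F_i$ on $\R^2$ have Fourier support
in $\{(s,\tau):s\in J_i,\ |\tau-\sigma(s)|\le CK^{-2}\}$. Then, for
$2\le p\le6$ and $\ve>0$,
\[
\Big\|\sum_iF_i\Big\|_{L^p(\R^2)}
\les_{C,\ve}K^\ve\Big(\sum_i\norm{F_i}_{L^p(\R^2)}^2\Big)^{1/2}.
\]
\end{prop}

The following consequence is standard.

\begin{lem}\label{lem:narrow}
Let $\phi\in\mc S$ and let $\mc F\subset\mc C_K$ be narrow. For $\al\in\mc F$,
let $G_\al$ be a Schwartz function on $\R^3$ with Fourier support in the
$K^{-2}$-neighborhood of $\ga(\al)$. Then
\[
\Big\|\sum_{\al\in\mc F}G_\al\Big\|_{L^5(\R^3)}
\les_\ve K^\ve\Big(\sum_{\al\in\mc F}\norm{G_\al}_{L^5(\R^3)}^2\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
Write the line in the definition of narrowness as $\{u:u\cdot e=b\}$ with
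$|e|=1$. We may assume $\mc F\neq\emptyset$, so that $|b|\les1$. In the
coordinates $\xi=se^\perp+ve$, the function $v\mapsto\phi(s,v)-bv$ is uniformly
convex. Let $v(s)$ be its minimizer and $\sigma(s)$ its minimum. Then
$v'=-\phi_{sv}/\phi_{vv}$ and $\sigma''=\det D^2\phi/\phi_{vv}$, evaluated at
$(s,v(s))$. It follows that $\Lambda^{-1}\le\sigma''\le\Lambda$ and
$|\sigma'''|\les1$.

If $(s,v)\in3\al$ with $\al\in\mc F$, then $|\phi_v(s,v)-b|\le21\rho$, and so
\[
|v-v(s)|\les K^{-1},\qquad|\phi(s,v)-bv-\sigma(s)|\les K^{-2}.
\]
By the first inequality, the projections $J_\al$ of the squares $3\al$ to the
$s$-axis have bounded overlap. By the second, the change of frequency
variables $(s,v,\tau)\mapsto(s,\tau-bv,v)$ maps the Fourier support of $G_\al$
into
\[
\{(s,\tau'):s\in J_\al,\ |\tau'-\sigma(s)|\les K^{-2}\}\times\R .
\]
Apply Proposition \ref{prop:BD} with the third spatial variable frozen, then
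integrate in that variable and use Minkowski's inequality.
\end{proof}

\subsection*{Lattice points on conics}
The arithmetic input consists of two classical consequences of the divisor
bound.

\begin{lem}\label{lem:conic}
Let $H\ge2$ and $\ve>0$.
\begin{enumerate}
\item[(a)] Let $q$ be an integral binary quadratic form with nonzero
discriminant and coefficients of modulus at most $H$, and let $0<|k|\le H$.
Then $q(m)=k$ has $O_\ve(H^\ve)$ solutions $m\in\Z^2$ with $|m|\le H$.
\item[(b)] Any ellipse in $\R^3$ contains $O_\ve(H^\ve)$ points of
$\Z^3\cap[-H,H]^3$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $q=am_1^2+bm_1m_2+cm_2^2$ have discriminant $D$. If $D$ is a square,
then $q$ factors over $\Z$ and the divisor bound applies. Otherwise $a\neq0$,
and each solution gives an algebraic integer $2am_1+bm_2+m_2\sqrt D$ of norm
$4ak$ whose conjugates are $O(H^2)$. The ring of integers of $\Q(\sqrt D)$ has
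$O_\ve(H^\ve)$ ideals of norm $4|ak|$. Each has $O(\log H)$ generators of the
above size, since a quadratic field has at most six roots of unity and a
fundamental unit is at least $(1+\sqrt5)/2$.

(b) Project the plane of the ellipse injectively to a coordinate plane. If the
image of the ellipse contains five points of $\Z^2\cap[-H,H]^2$, they
determine its equation. By Cramer's rule this equation can be taken to have
integer coefficients of size $H^{O(1)}$. Moving the center to the origin and
clearing denominators, we arrive at the situation of (a), with $H^{O(1)}$ in
place of $H$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Theorem \ref{thm:main} is first reduced to a trilinear estimate, Proposition
\ref{prop:trilinear}. That estimate is reduced in turn to Lemma \ref{lem:key},
which is proved at the end of the section.

Let $N\ge1$ be dyadic and $R\ge1$. An \emph{$(N,R)$-configuration} is a pair
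$(\phi,X)$ with $\phi\in\mc S$ and $X\subset[0,1)^2$ such that
\begin{itemize}
\item each dyadic square of side $1/N$ contains at most one point of $X$;
\item $\ga(X)$ is contained in a translate of a lattice in $\R^3$;
\item each $h\neq0$ has at most $R$ representations $h=\ga(\xi)-\ga(\eta)$
with $\xi,\eta\in X$.
\end{itemize}
Given $c:X\to\C$ and $Y\subset[0,1)^2$, put
\[
f_Y(x):=\sum_{\xi\in X\cap Y}c_\xi e^{i\ga(\xi)\cdot x},\qquad
m(Y):=\sum_{\xi\in X\cap Y}|c_\xi|^2,\qquad f:=f_{[0,1)^2}.
\]
By the second condition, the functions $|f_Y|$ are periodic with respect to a
common lattice. By the first, $\#X\le N^2$, and hence
\begin{equation}\label{eq:trivial}
|f_Y|\le N\norm{c}_{\ell^2}.
\end{equation}
Once $K$ is fixed, we use the notation
\[
g^*(x):=\sup_{y\in B(x,K^2)}|g(y)| .
\]

\begin{prop}\label{prop:trilinear}
Let $K\ge2$ and $N\ge K^2$ be dyadic. Let $(\phi,X)$ be an
$(N,R)$-configuration and $\norm{c}_{\ell^2}\le1$. Then, for every transversal
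triple $(\al_1,\al_2,\al_3)$ in $\mc C_K$ and every $\ve>0$,
\begin{equation}\label{eq:trilinear}
\E\min_{j=1,2,3}(f_{\al_j}^*)^5\les_{K,\ve}N^\ve R .
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} (assuming Proposition
\ref{prop:trilinear})]
Let $D(N)$ be the least constant such that
\[
(\E|f|^5)^{1/5}\le D(N)R^{1/5}\norm{c}_{\ell^2}
\]
for all $R\ge1$, all $(N,R)$-configurations and all $c$. By
\eqref{eq:trivial}, $D(N)\le N$.

It suffices to prove $D(N)\les_\ve N^\ve$ for every $\Lambda$. To see this,
note that near each of its points $\Sigma$ lies, after a rigid motion, on the
graph of a positive definite quadratic form plus a remainder vanishing to
third order. Cutting off the remainder outside a small disc, we obtain a
globally defined, uniformly convex function. Thus $\Sigma$ is covered by
finitely many patches, each affinely equivalent to a subset of $\ga([0,1)^2)$
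for some $\phi\in\mc S$, with $\Lambda$ depending on $\Sigma$. The part of $A$
belonging to one patch becomes an $(N',R(A))$-configuration with
$N'\les_\Sigma N$, and \eqref{eq:main} follows from the triangle inequality.

Now let $K\ge2$ and $N\ge K^2$ be dyadic. We claim that
\begin{equation}\label{eq:recursion}
D(N)\le C_\ve K^\ve D(N/K)+C_{K,\ve}N^\ve .
\end{equation}
Take an $(N,R)$-configuration and $\norm{c}_{\ell^2}=1$. For $x\in\R^3$, let
$\norm{g}_x$ be the $L^5$ norm of $g$ with respect to normalized Lebesgue
measure on $B(x,K^2)$, and set
\[
\mc F(x):=\Big\{\al\in\mc C_K:f_\al^*(x)>\frac{\norm{f}_x}{2K^2}\Big\}.
\]
The squares outside $\mc F(x)$ contribute at most $\frac12\norm{f}_x$ to $|f|$
on $B(x,K^2)$. Hence
\begin{equation}\label{eq:significant}
\norm{f}_x\le2\Big\|\sum_{\al\in\mc F(x)}f_\al\Big\|_x .
\end{equation}
If $\mc F(x)$ is narrow, we apply Lemma \ref{lem:narrow} to
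$G_\al:=f_\al\,\psi(K^{-2}(\cdot-x))$. With
$W:=K^{-6}|\psi(K^{-2}\cdot)|^5$, \eqref{eq:significant} then gives
\[
\norm{f}_x\les_\ve K^\ve
\Big(\sum_{\al\in\mc C_K}\big(|f_\al|^5*W(x)\big)^{2/5}\Big)^{1/2}.
\]
If $\mc F(x)$ is not narrow, it contains a transversal triple by Lemma
\ref{lem:dichotomy}, and for this triple
$\norm{f}_x\le2K^2\min_jf_{\al_j}^*(x)$.

We have $\E\norm{f}_x^5=\E|f|^5$ and $\int W\les1$, and there are at most
$K^6$ triples. Thus Minkowski's inequality and Proposition
\ref{prop:trilinear} yield
\begin{equation}\label{eq:broadnarrow}
(\E|f|^5)^{1/5}\le
C_\ve K^\ve\Big(\sum_{\al\in\mc C_K}(\E|f_\al|^5)^{2/5}\Big)^{1/2}
+C_{K,\ve}N^\ve R^{1/5}.
\end{equation}
For $\al=\xi_0+K^{-1}[0,1)^2$, define $X_\al:=K\big((X\cap\al)-\xi_0\big)$ and
\[
\phi_\al(\xi):=K^2\Big(\phi\big(\xi_0+\tfrac\xi K\big)-\phi(\xi_0)
-\nabla\phi(\xi_0)\cdot\tfrac\xi K\Big).
\]
Then $\phi_\al\in\mc S$, and an invertible affine map of $\R^3$ sends
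$\ga(\xi_0+\xi/K)$ to $(\xi,\phi_\al(\xi))$ for all $\xi$. Such a map preserves
the multiplicities of differences. Therefore $(\phi_\al,X_\al)$ is an
$(N/K,R)$-configuration, and
\[
(\E|f_\al|^5)^{1/5}\le D(N/K)R^{1/5}m(\al)^{1/2}.
\]
Inserting this in \eqref{eq:broadnarrow} proves \eqref{eq:recursion}.

Finally, fix $K$ so large that $C_\ve K^\ve\le\frac12K^{2\ve}$. Since
$D(N)\le K^2$ for $N<K^2$, induction on $N$ in \eqref{eq:recursion} gives
$D(N)\le\max\{K^2,2C_{K,\ve}\}N^{2\ve}$.
\end{proof}

For the rest of this section we fix $K$, $N$, $(\phi,X)$, $c$ and
$(\al_1,\al_2,\al_3)$ as in Proposition \ref{prop:trilinear}. Let $B\ge1$ and
let $\de\in[N^{-1},K^{-2}]$ be dyadic. We call $Y\subset[0,1)^2$ a
\emph{$(B,\de)$-set} if it is a union of at most $4K^4B$ dyadic squares
$\theta$ of side $\de$, each with $m(\theta)\le1/B$. The next lemma is the
central estimate.

\begin{lem}\label{lem:key}
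There is a constant $C_K\ge1$ with the following property. Let $B\ge1$. For
$j=1,2,3$, let $Y_j$ be a $(B,\de_j)$-set and $g_j:=f_{\al_j\cap Y_j}$. Then,
for every $\ve>0$,
\begin{equation}\label{eq:key}
\PP\Big(\min_{j=1,2,3}g_j^*>C_KB^{1/2}\Big)\les_{K,\ve}N^\ve RB^{-5/2}.
\end{equation}
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:trilinear} (assuming Lemma
\ref{lem:key})]
Let $L:=\log_2N$ and $\mu\ge2C_KL$, and define $B\ge1$ by
\[
\mu=2C_KLB^{1/2}.
\]
Call a dyadic square $\theta\subset[0,1)^2$ \emph{heavy} if its side exceeds
$K^{-2}$ or if $m(\theta)>1/B$. The parent of a heavy square is heavy. For
dyadic $\de\in[N^{-1},K^{-2}]$, let $Y^\de$ be the union of those squares of
side $\de$ which are not heavy but have a heavy parent. There are at most $L$
such values of $\de$, and the sets $Y^\de$ are disjoint.

Each $Y^\de$ is a $(B,\de)$-set. Indeed, for $\de=K^{-2}$ there are only $K^4$
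squares. For smaller $\de$ each parent has mass greater than $1/B$, so there
are at most $B$ parents.

If $\xi\in X$ lies in none of the $Y^\de$, then the dyadic square of side
$1/N$ containing $\xi$ is heavy. It contains no other point of $X$, so
$|c_\xi|^2>1/B$. The sum of $|c_\xi|$ over all such points is at most
$B^{1/2}\sum_\xi|c_\xi|^2\le\mu/2$. Consequently
\[
f_{\al_j}^*\le\frac\mu2+\sum_\de f_{\al_j\cap Y^\de}^* .
\]
So wherever $\min_jf_{\al_j}^*>\mu$, there exist $\de_1,\de_2,\de_3$ with
\[
f_{\al_j\cap Y^{\de_j}}^*>\frac\mu{2L}=C_KB^{1/2}\qquad(j=1,2,3).
\]
Summing \eqref{eq:key} over the at most $L^3$ choices of the $\de_j$, we get
\[
\PP\Big(\min_jf_{\al_j}^*>\mu\Big)\les_{K,\ve}L^8N^\ve R\mu^{-5}.
\]
The left side vanishes for $\mu\ge N$ by \eqref{eq:trivial}. Integrating
against $5\mu^4\,d\mu$, and using the bound $\PP\le1$ for $\mu<2C_KL$, we
conclude that
\[
\E\min_j(f_{\al_j}^*)^5\les_{K,\ve}L^5+L^9N^\ve R .
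\]
As $\ve$ is arbitrary, this is \eqref{eq:trilinear}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
By symmetry we may assume that $\de:=\de_1$ is the smallest of the three
scales. Put $w:=\psi^2$ and $I:=\int w\ge1$. For $x\in\R^3$ define
\[
G_{j,x}(y):=g_j(y)\,\psi(\de(y-x)),\qquad
Z_j(x):=\de^3\norm{G_{j,x}}_{L^2(\R^3)}^2 .
\]
Thus $Z_j$ is a local average of $|g_j|^2$ at scale $1/\de$. The Fourier
support of $G_{j,x}$ lies in the $\de$-neighborhood of $\ga(\al_j\cap Y_j)$.
Since $K^2\le1/\de$ and $\psi\ge1$ on $B(0,2)$, we have
\begin{equation}\label{eq:gG}
g_j^*(y)\le G_{j,x}^*(y)\qquad\text{for }y\in B(x,1/\de).
\end{equation}

\emph{Step 1: Large values force a large local average.}
The set $Y_1$ consists of at most $4K^4B$ squares of side $\de$, and $\ga$ is
Lipschitz on $[0,1)^2$. So the Fourier support of $G_{1,x}$ has measure
$\les K^4B\de^3$. By Fourier inversion, Cauchy--Schwarz and Plancherel,
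\[
\norm{G_{1,x}}_{L^\infty}^2
\les K^4B\de^3\norm{G_{1,x}}_{L^2}^2=K^4BZ_1(x).
\]
Let $E$ be the set in \eqref{eq:key}. In view of \eqref{eq:gG}, we can fix
$C_K$ so large that
\begin{equation}\label{eq:step1}
E\cap B(x,1/\de)\neq\emptyset\quad\Longrightarrow\quad Z_1(x)\ge2I .
\end{equation}

\emph{Step 2: The density of $E$ in a ball.}
The Fourier supports of all the $G_{j,x}$ lie in a ball of radius $O(1)$.
Hence $G_{j,x}=G_{j,x}*\chi$ for a fixed Schwartz function $\chi$, and
\[
G_{j,x}^*\le|G_{j,x}|*\chi^*,\qquad\norm{\chi^*}_{L^1}\les_K1 .
\]
Translations change neither Fourier supports nor $L^2$ norms. So \eqref{eq:gG}
and Proposition \ref{prop:BCT} give
\begin{align*}
\int_{B(x,1/\de)}g_1^*g_2^*g_3^*
&\les_K\sup_{z_1,z_2,z_3\in\R^3}
\int_{B(x,1/\de)}\prod_{j=1}^3|G_{j,x}(y-z_j)|\,dy\\
&\les_{K,\ve}\de^{3/2-\ve}\prod_{j=1}^3\big(\de^{-3}Z_j(x)\big)^{1/2}
=\de^{-3-\ve}\big(Z_1Z_2Z_3\big)^{1/2}(x).
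\end{align*}
On $E$ the integrand on the left exceeds $B^{3/2}$. Using \eqref{eq:step1} and
$\de\ge1/N$, we find
\[
\frac{|E\cap B(x,1/\de)|}{|B(x,1/\de)|}
\les_{K,\ve}N^\ve B^{-3/2}\,1_{Z_1(x)\ge2I}\,\big(Z_1Z_2Z_3\big)^{1/2}(x).
\]
The mean value in $x$ of the left side is $\PP(E)$. Therefore
\begin{equation}\label{eq:step2}
\PP(E)\les_{K,\ve}N^\ve B^{-3/2}\,
\E\Big[1_{Z_1\ge2I}\,(Z_1Z_2Z_3)^{1/2}\Big].
\end{equation}

\emph{Step 3: The variance of the local averages.}
Let $X_j:=X\cap\al_j\cap Y_j$. Expanding the square, we have
$Z_j=I\,m(X_j)+V_j$, where
\[
V_j(x)=\sum_{h\neq0}\widehat w(h/\de)
\Bigg(\sum_{\substack{\xi,\eta\in X_j\\ \ga(\xi)-\ga(\eta)=h}}
c_\xi\overline{c_\eta}\Bigg)e^{ih\cdot x}
\]
and $\widehat w(\zeta)=\int e^{-i\zeta\cdot y}w(y)\,dy$. The function
$\widehat w$ is bounded by $I$ and supported in $B(0,2)$. Each inner sum has
at most $R$ terms, so Parseval's identity and Cauchy--Schwarz give
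\[
\E V_j^2\le I^2R\sum_{\substack{\xi,\eta\in X_j\\|\xi-\eta|\le2\de}}
|c_\xi|^2|c_\eta|^2 .
\]
Because $\de\le\de_j$, a disc of radius $2\de$ meets only $O(1)$ of the
squares that make up $Y_j$, and each of them has mass at most $1/B$. Summing
first in $\eta$ and then in $\xi$, we obtain
\begin{equation}\label{eq:step3}
\E V_j^2\les RB^{-1}\qquad(j=1,2,3).
\end{equation}

To conclude, put $V:=\max_j|V_j|$ and recall that $m(X_j)\le1$. Where
$Z_1\ge2I$, we have $V\ge I\ge1$, and hence $Z_j\le I+V\le2V$ for each $j$.
Thus
\[
1_{Z_1\ge2I}\,(Z_1Z_2Z_3)^{1/2}\les V^2\le V_1^2+V_2^2+V_3^2 .
\]
Now \eqref{eq:key} follows from \eqref{eq:step2} and \eqref{eq:step3}.
\end{proof}

Theorem \ref{thm:main} is now proved, and by Remark \ref{rem:implies} so is
Theorem \ref{thm:eigen}.

\section{Proof of Theorem \ref{thm:stri}}\label{sec:stri}

In each case the solution is a trigonometric polynomial on $\T^3$ with
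frequencies $(n,P(n))$, $n\in\Z^2$, for an integer polynomial $P$. We will
repeatedly use that a partition of the frequencies into $J$ classes costs at
most a factor $J^{1/2}$, by the triangle and Cauchy--Schwarz inequalities.

\begin{proof}[Proof of (i)]
Let $A:=\{(n,-|n|^2):n\in S\}$. The map $(n,k)\mapsto(n/N,k/N^2)$ sends $A$ to
a $\frac1N$-separated subset of a fixed compact piece of a paraboloid. A
nonzero difference $(h,k)$ of points of $A$ has $h\neq0$. The equation
$|n|^2-|n+h|^2=k$ then confines $n$ to a line. Hence $R(A)\le R$, and Theorem
\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of (ii)]
The zero frequency is harmless, and there are $O(\log 2N)$ dyadic annuli. So
we may restrict to $H\le|n|<2H$, where $1\le H\le2N$. The graph of
$|\xi|^{2j}$ over $1\le|\xi|\le2$ has positive Gaussian curvature. By Lemma
\ref{lem:conic}, the lattice points of the annulus can be split into
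$O_\ve(N^\ve)$ classes, on each of which $n\mapsto|n|$ is injective.

Let $n$ and $n+h$ be distinct points of one class, and put
$k:=|n+h|^{2j}-|n|^{2j}$. Then $0<|k|\les_jN^{2j}$, and
$\ell:=|n+h|^2-|n|^2$ divides $k$. Given $(h,k)$, this leaves
$O_{j,\ve}(N^\ve)$ values of $\ell$. Since $j\ge2$ and $\ell\neq0$, the
function $b\mapsto(b+\ell)^j-b^j$ is strictly monotone for
$b\ge\max\{0,-\ell\}$. So $k$ and $\ell$ determine $|n|$ and $|n+h|$. The
point $n$ then lies on two circles with different centers, which leaves at
most two choices.

Thus the lift $A$ of each class to the graph has $R(A)\les_{j,\ve}N^\ve$. We
apply Theorem \ref{thm:main} with the map $(n,k)\mapsto(n/H,k/H^{2j})$.
\end{proof}

\begin{proof}[Proof of (iii)]
The cases $p=2$ and $p=\infty$ are immediate, so by interpolation it suffices
to treat $p=5$. On $[1,2]\times[0,1]$ we have
\[
\det D^2\omega=12\xi_1^2+36\xi_1\xi_2-4\xi_2^2\ge8 .
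\]
Hence the graph of $\omega$ over this square has positive Gaussian curvature.
The map $(n,k)\mapsto(n/N,k/N^3)$ sends the frequencies to a
$\frac1N$-separated subset of this graph.

For $h\in\Z^2\setminus\{0\}$, consider the binary quadratic form
\[
q_h(m):=h\cdot\nabla\omega(m)=3h_1m_1^2+2h_2m_1m_2+(h_1+3h_2)m_2^2 .
\]
Its discriminant $4(h_2^2-9h_1h_2-3h_1^2)$ is nonzero, because $93$ is not a
square. For distinct $n,n'\in S$, put $h:=n'-n$ and $m:=n'+n$. Then
\begin{equation}\label{eq:cubicdiff}
4\big(\omega(n')-\omega(n)\big)=q_h(m)+\omega(h).
\end{equation}
Call the pair $\{n,n'\}$ \emph{exceptional} if $q_h(m)=0$.

We claim that each $n\in S$ belongs to $O_\ve(N^\ve)$ exceptional pairs. Write
$m=\ell v$ with $v\in\Z^2$ primitive and $\ell\ge1$. Since $h=m-2n$, Euler's
identity turns $q_h(m)=0$ into
\[
3\ell\,\omega(v)=q_{2n}(v).
\]
The cubic form $\omega$ is irreducible over $\Q$. So $\omega(v)\neq0$, and $v$
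determines $\ell$ and hence $n'$. Irreducibility also shows that the resultant
$\varrho$ of $\omega$ and $q_{2n}$ is nonzero, and we have $|\varrho|\les N^3$.
Both $\varrho v_1^4$ and $\varrho v_2^4$ are integer combinations of
$\omega(v)$ and $q_{2n}(v)$. As $\omega(v)$ divides $q_{2n}(v)$ and $v$ is
primitive, $\omega(v)$ divides $\varrho$. By the theorem of Bombieri--Schmidt
\cite{BS87}, the Thue equation $|\omega(v)|=r$ with $r\ge1$ has $O(3^\nu)$
primitive solutions, where $\nu$ is the number of distinct prime factors of
$r$. Summing over the divisors $r$ of $\varrho$ proves the claim.

By greedy coloring, $S$ splits into $O_\ve(N^\ve)$ classes none of which
contains an exceptional pair. Within one class, fix $h=n'-n\neq0$ and
$k=\omega(n')-\omega(n)$. By \eqref{eq:cubicdiff}, $m$ solves
$q_h(m)=4k-\omega(h)$, and the right side is nonzero and $O(N^3)$. Lemma
\ref{lem:conic}(a) leaves $O_\ve(N^\ve)$ choices of $m$, and so of $(n,n')$.
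Thus the lift $A$ of each class has $R(A)\les_\ve N^\ve$, and Theorem
\ref{thm:main} finishes the proof.
\end{proof}

\begin{rem}\label{rem:sharp}
Take $N=R\in\mathbb N$, $S=[1,R]^2\cap\Z^2$ and $\widehat{u_0}=1_S$ in (i).
The solution has modulus $\gtrsim R^2$ when $|x|\ll R^{-1}$ and
$0\le t\ll R^{-2}$. Hence its $L^5$ norm is
$\gtrsim R^{1/5}\norm{u_0}_{L^2}$, and the power of $R(A)$ in \eqref{eq:main}
cannot be lowered.

In (iii), the choice $\widehat{u_0}=1_{S'}$ with $S'\subset S$ gives modulus
$\gtrsim\#S'$ when $|x|\ll N^{-1}$ and $0\le t\ll N^{-3}$. So the $L^p$ norm
of the solution is $\gtrsim(\#S')^{1/2}N^{-5/p}\norm{u_0}_{L^2}$. With $S'=S$,
and with $S'$ a single point for the constant term, this shows that (iii) is
sharp up to $N^\ve$. If $S'$ is the largest of the classes constructed above,
then $\#S'\gtrsim_\ve N^{2-\ve}$ and its lift $A$ has $R(A)\les_\ve N^\ve$.
Therefore \eqref{eq:main} fails with $L^p$ in place of $L^5$ for every $p>5$,
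whatever power of $R(A)$ is allowed.
\end{rem}

\end{document}
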